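\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title[Reconstruction under a chain condition]{Reconstruction of $\omega$-categorical structures\\ from their abstract automorphism group\\ under a chain condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\newcommand{\acl}{\operatorname{acl}^{\mathrm{eq}}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
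\newcommand{\cD}{\mathcal D}
\newcommand{\bA}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\St}[1]{G_{(#1)}}
\newcommand{\So}[1]{G^{\circ}_{(#1)}}

\begin{document}

\begin{abstract}
Let $\cM$ be a countable $\omega$-categorical structure without algebraicity in which every $1$-type over a finite set carries an invariant S1 ideal. We prove that $\Aut(\cM)$ has exactly one Polish group topology. Hence the abstract group determines $\cM$ up to bi-interpretability among all $\omega$-categorical structures, and up to bi-definability among those without algebraicity. The hypothesis on types holds whenever $\Aut(\cM)$ is amenable, whenever the theory of $\cM$ is simple, and whenever it is $\mathrm{NTP}_2$ and finite sets are extension bases. The proof uses neither generic automorphisms nor the small index property, which fails for some of these structures.
\end{abstract}

\maketitle

\section{Introduction and the Result}\label{sect:intro}

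Which $\omega$-categorical structures can be recovered from their automorphism group alone? If the group is given with the topology of pointwise convergence, then all of them can, up to bi-interpretability~\cite{AZ}. For the abstract group this is false, by an example of Evans and Hewitt~\cite{EH}. Bodirsky, Evans, Kompatscher and Pinsker~\cite{BEKP} showed that the failure persists for endomorphism monoids and polymorphism clones, and that one of the two structures can be given a finite language.

These counterexamples depend on a finite central subgroup. Such a subgroup cannot exist if the structure has \emph{no algebraicity}, that is, if the pointwise stabilizer of each finite set has only infinite orbits outside that set. Whether structures without algebraicity are determined by their abstract automorphism groups is a problem going back to Rubin~\cite{Rubin}. The recent survey of Marimon and Pinsker~\cite{MP} records a positive answer for monoids of elementary embeddings, and describes the case of groups as wide open.

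Two methods have produced positive answers for groups. The first is to prove the \emph{small index property}, which says that all subgroups of countable index are open. This is usually done with generic tuples of automorphisms~\cite{HHLS,Herwig,KR}; see also~\cite{PS}, and the recent preprint~\cite{Lupini} on the random poset. The second is Rubin's method of weak $\forall\exists$-interpretations~\cite{Rubin}, extended by Barbina and Macpherson~\cite{BM}. It codes points by generic pairs of automorphisms with a common fixed point. Both methods have required detailed control over the amalgamation of finite partial automorphisms. Moreover, the small index property can fail without algebraicity, as in an example of Cherlin and Hrushovski (see~\cite{Lascar91}); its failure for a finitely homogeneous structure is announced in~\cite{CFKP}.

We solve the problem under a hypothesis that concerns only definable sets in one variable. It uses the S1 property of Hrushovski~\cite{Hru}. Let $\cM$ be a countable $\omega$-categorical structure with domain $M$, let $G=\Aut(\cM)$, and write $\St B$ for the pointwise stabilizer of $B\subseteq M$.

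\begin{defn}\label{def:S1}
Let $B\subseteq M$ be finite and let $D\subseteq M$ be an orbit of $\St B$. An \emph{S1 ideal} on $D$ is a proper $\St B$-invariant ideal $I$ in the Boolean algebra of subsets of $D$ definable with parameters, with the following property: if $Z\notin I$ and $g_0,g_1,\ldots\in\St B$, then $g_iZ\cap g_jZ\notin I$ for some $i<j$.

We say that $\cM$ satisfies the \emph{chain condition} if there is a finite $A_0\subseteq M$ such that for every finite $B\supseteq A_0$, each orbit of $\St B$ on $M\setminus B$ carries an S1 ideal.
\end{defn}

\begin{thm}\label{thm:main}
Let $\cM$ be a countably infinite $\omega$-categorical structure which has no algebraicity and satisfies the chain condition. Then the topology of pointwise convergence is the only Polish group topology on $\Aut(\cM)$.
\end{thm}

The null sets of an invariant measure form an S1 ideal, and in many theories so do the forking formulas. This gives the following.

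\begin{cor}\label{cor:main}
Let $\cM$ be a countably infinite $\omega$-categorical structure without algebraicity. Suppose that one of the following holds, possibly after naming finitely many elements:
\begin{itemize}
\item[(a)] the topological group $\Aut(\cM)$ is amenable;
\item[(b)] every $1$-type over a finite set $B$ extends to a $B$-invariant Keisler measure;
\item[(c)] the theory of $\cM$ is simple, or more generally it is $\mathrm{NTP}_2$ and no type over a finite set forks over that set.
\end{itemize}
Then every isomorphism from $\Aut(\cM)$ onto a Polish group is a homeomorphism. In particular, let $\cN$ be any countable $\omega$-categorical structure with $\Aut(\cN)\cong\Aut(\cM)$ as abstract groups. Then $\cM$ and $\cN$ are bi-interpretable, and if $\cN$ has no algebraicity they are bi-definable.
\end{cor}

The corollary restricts neither the language of $\cM$ nor its imaginaries. Case~(a) includes the homogeneous structures with the Ramsey property and those with the extension property for partial automorphisms. Case~(b) is a form of first-order amenability~\cite{HKP}, and includes the structures with a stationary independence relation.

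The theorem is sharp in two respects. The structures of~\cite[Section~3.3]{BEKP} partition the injective $n$-tuples into $n$ classes, for every $n$. Assigning classes independently and uniformly to the tuples containing a new point gives invariant measures, so these structures satisfy the chain condition. One of them is the Cherlin--Hrushovski structure. Hence uniqueness of the topology cannot be improved to automatic continuity. The counterexample $\Delta$ of~\cite{BEKP} arises from another of them by adding a finite orbit. Hence the assumption on algebraicity cannot be omitted. We do not know whether the chain condition can be omitted, so Rubin's problem in full generality remains open; see Section~\ref{sect:open}.

The proof has two main parts. The first uses the chain condition to factor sequences of automorphisms through two closed subgroups in which all types have invariant extensions. These subgroups need not be oligomorphic. The second shows that any such subgroup maps continuously into $G$, whichever Polish group topology $G$ is given. As in Rubin's method we recognize points as fixed points. However, we test an automorphism against a random element of a copy of $\Aut(\Q,<)$, and no generic element is needed.

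\section{Preliminaries}\label{sect:prelims}

Throughout, $\cM$ is as in Theorem~\ref{thm:main} and $A_0$ is as in Definition~\ref{def:S1}. Topological notions refer to pointwise convergence unless another topology is named.

\begin{nota}
We set $H:=\St{A_0}$. The letters $A,B,C,E$, with or without decorations, denote finite subsets of $M$ containing $A_0$. We write $Ca$ for $C\cup\{a\}$. We fix an arbitrary Polish group topology $\sigma$ on $G$, and set $\Lambda:=\Aut(\Q,<)$.
\end{nota}

Let $\So B$ be the intersection of the open subgroups of finite index in $\St B$. It is the pointwise stabilizer of $\acl(B)$. We use the following standard consequences of $\omega$-categoricity. The \emph{Galois group} $\St B/\So B$ is profinite. The orbits of $\So B$ on $M^n$ are the types over $\acl(B)$, and there are finitely many of them. If $B\subseteq C$, then $\So C\leq\So B$.

We also need four results from the literature.
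\begin{itemize}
\item[(F1)] Let $\Delta$ be a finite set of stable formulas. Every type over $\acl(E)$ is consistent with a complete $\Delta$-type over $M$ that is definable over $\acl(E)$ \cite[Chapter~1, Section~2]{Pillay}.
\item[(F2)] Every homomorphism from $\Lambda$ to a Polish group is continuous~\cite{RS}.
\item[(F3)] Every universally measurable homomorphism between Polish groups is continuous~\cite{Ros}.
\item[(F4)] Let $X,Y$ be Polish spaces. A map $X\to Y$ with analytic graph is Borel. If $R\subseteq X\times Y$ is analytic and $\mu$ is a Borel probability measure on $Y$, then $\{x:\mu(R_x)=1\}$ is analytic \cite[14.12 and 29.26]{Kechris}.
\end{itemize}

An intersection of S1 ideals is an S1 ideal. So each orbit $D$ of $\St B$ on $M\setminus B$ carries a least one, $I_{B,D}$, and $gI_{B,D}=I_{gB,gD}$ for $g\in H$. Since $D$ is infinite, $I_{B,D}$ contains all singletons. When $B$ and $D$ are understood and $C\supseteq B$, we call $a\in D$ \emph{wide over $C$} if $\St Ca\notin I_{B,D}$. Such an element lies outside $C$. Every $C$-definable subset of $D$ outside the ideal contains an element that is wide over $C$.

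\begin{lem}\label{lem:S1}
Let $Z\notin I_{B,D}$, let $g_0,g_1,\ldots\in\St B$, and let $n\geq1$. There are $n$ indices $i$ such that the intersection of the corresponding sets $g_iZ$ is not in $I_{B,D}$.
\end{lem}

\begin{proof}
There are infinitely many disjoint pairs $\{i,j\}$ with $g_iZ\cap g_jZ\notin I_{B,D}$. These intersections are instances of one formula, so infinitely many of them are conjugate under $\St B$. Repeating the argument for them doubles the number of indices.
\end{proof}

The following notion links the two parts of the proof.

\begin{defn}
Let $S\leq H$ be closed. An \emph{invariant type} $q$ of $S$ with \emph{base} $B$ assigns to each $C\supseteq B$ an orbit $q(C)\subseteq M\setminus C$ of $S_{(C)}$, such that
\[
q(C')\subseteq q(C)\ \text{ for } C\subseteq C',\qquad s\,q(C)=q(sC)\ \text{ for } s\in S_{(B)}.
\]
We say that $S$ \emph{has invariant types} if for all $B$ and $a\notin B$ there is such a $q$ with base $B$ and $a\in q(B)$.
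\end{defn}

\section{The Proof}\label{sect:proof}

\subsection{Overview}
We proceed in five steps.
\begin{itemize}
\item[(1)] We describe expansions of $\cM$ by ultrafilters on a Boolean algebra with an $H$-action. If the algebra is recurrent, then two amalgamation problems for such expansions can be solved on the same amalgam in $\cM$ (Section~\ref{sect:rec}).
\item[(2)] By the chain condition, there is a recurrent algebra for which one-point extensions can be continued in an invariant way (Section~\ref{sect:adjoin}).
\item[(3)] Let $A_1\subseteq A_2\subseteq\cdots$ exhaust $M$. Any sequence $g_n\in\So{A_n}$ is the product of two sequences tending to $1$, each lying in a closed subgroup with invariant types (Section~\ref{sect:factor}).
\item[(4)] If $S$ has invariant types, then the inclusion $S\to(G,\sigma)$ is continuous (Sections~\ref{sect:test} and~\ref{sect:cover}). Hence every $\sigma$-neighbourhood of $1$ contains some $\So A$.
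\item[(5)] The groups $\So A$ need not be open. We show that the remaining discrepancy between the two topologies is a normal subgroup with finite orbits, and is therefore trivial (Section~\ref{sect:galois}).
\end{itemize}

\subsection{Recurrent Boolean algebras}\label{sect:rec}

An \emph{$H$-algebra} is a non-trivial Boolean algebra $\bA$ on which $H$ acts by automorphisms, with open stabilizers. Let $\bA_B$ be the subalgebra of elements fixed by $\St B$. Let $\bA^\circ_B$ be the subalgebra of elements with finite $\St B$-orbit; these are fixed by $\So B$. A \emph{pattern} on $B$ is an ultrafilter on $\bA_B$, and a \emph{strong pattern} on $B$ is an ultrafilter on $\bA^\circ_B$.

We call $\bA$ \emph{recurrent} if no non-zero element has infinitely many pairwise disjoint translates. By oligomorphy and K\"onig's lemma, there is then a finite bound, depending on the element, on the number of pairwise disjoint translates. We call $\bA$ \emph{full} if it consists of all elements with open stabilizer in some complete Boolean algebra with an $H$-action. In a full algebra we put
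\[
\sat_CU:=\bigvee\{gU:g\in\St C\}\in\bA_C .
\]

The first lemma is a version of the independence theorem for S1 ideals in~\cite[Section~2]{Hru}, and we follow the idea of its proof.

\begin{lem}\label{lem:mixing}
Let $\bA$ be recurrent and $U_1,U_2,V_1,V_2\in\bA$. Suppose that for $j=1,2$ there is $g_j\in\So E$ with $g_jU_j\wedge V_j\neq0$. Then one can choose $g_1=g_2$.
\end{lem}

\begin{proof}
Take a tuple $\bar a$ whose stabilizer in $H$ fixes all four elements. For $g\in H$ and $\bar x=g\bar a$ write $U_j(\bar x):=gU_j$ and $V_j(\bar x):=gV_j$. On the orbit $H\bar a$ let $R_j(\bar x,\bar y)$ be the relation $U_j(\bar x)\wedge V_j(\bar y)\neq0$. It is definable over $A_0$.

There is no infinite sequence $(\bar x_i,\bar y_i)$ such that $R_j(\bar x_i,\bar y_i)$ for all $i$ and $\neg R_j(\bar x_i,\bar y_l)$ for all $l<i$. Otherwise the elements $U_j(\bar x_i)\wedge V_j(\bar y_i)$ would be non-zero and pairwise disjoint, and infinitely many of them would be conjugate. In particular, $R_j$ is stable.

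Let $O:=\So E\bar a$. By (F1), some $\So E$-invariant $\{R_1,R_2\}$-type over $M$ is consistent with $\bar x\in O$. It gives $R_j(\bar x,\bar y)$ the same truth value for all $\bar y\in O$. Suppose that this value is false. Then for any finitely many $\bar y\in O$, some $\bar x\in O$ is $R_j$-related to none of them. By hypothesis, every $\bar x\in O$ is $R_j$-related to some $\bar y\in O$. These two facts produce a sequence of the excluded kind. So the value is true for both $j$, and some $\bar x\in O$ satisfies $R_1(\bar x,\bar a)\wedge R_2(\bar x,\bar a)$.
\end{proof}

\begin{lem}\label{lem:amalg}
Let $\bA$ be the union of an increasing sequence of full recurrent $H$-algebras.
\begin{enumerate}
\item[(1)] Let $E\subseteq A\cap C$. For $j=1,2$ let $r_j$ be a strong pattern on $A$ and $s_j$ a strong pattern on $C$, such that $r_j$ and $s_j$ agree on $\bA_E^\circ$. Then there is $g\in\So E$ such that each of $gr_1\cup s_1$ and $gr_2\cup s_2$ extends to an ultrafilter on $\bA$.
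\item[(2)] Two strong patterns on $C$ which agree on $\bA_C$ are conjugate under $\St C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $U_j\in r_j$ and $V_j\in s_j$, and work in a full recurrent subalgebra containing these four elements. The join of the $\So E$-orbit of $U_j$ is fixed by $\So E$ and by an open subgroup, so it lies in $\bA^\circ_E$. It belongs to $r_j$, hence to $s_j$, and so it meets $V_j$. Thus Lemma~\ref{lem:mixing} applies, and the set
\[
\{g\in\So E: gU_1\wedge V_1\neq0\text{ and }gU_2\wedge V_2\neq0\}
\]
is non-empty. It defines a closed subset of the double coset space $\So C\backslash\So E/\So A$. That space is compact, because $\So C$ has finitely many orbits on $M^{|A|}$ and $\St A/\So A$ is compact. As the $U_j$ and $V_j$ vary, these closed sets have the finite intersection property. Any $g$ in their intersection is as required.

(2) Call the patterns $s$ and $s'$. For $U\in s$, the join of the finite $\St C$-orbit of $U$ lies in $s\cap\bA_C\subseteq s'$. So $gU\in s'$ for some $g\in\St C$. By compactness of $\St C/\So C$, one $g$ works for all $U\in s$.
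\end{proof}

\subsection{Adjoining invariant extensions}\label{sect:adjoin}

A \emph{one-point extension over $C$} is a pair $(a,r)$, where $a\notin C$ and $r$ is a pattern on $Ca$, taken up to the action of $\St C$. It restricts to a one-point extension over any $B\subseteq C$.

Let $(a,r)$ be a one-point extension over $B$. An \emph{extension rule} for $(a,r)$ is a map $F$ of the following kind. Its arguments are the pairs $(C,s)$, where $C\supseteq B$ and $s$ is a pattern on $C$ agreeing with $r$ on $\bA_B$. Its value $F(C,s)$ is a one-point extension $(a',s')$ over $C$ with $s\subseteq s'$, whose restriction to $B$ is $(a,r)$. Finally, $F$ commutes with restriction and with the action of $\St B$.

\begin{prop}\label{prop:algebra}
There is an $H$-algebra which is the union of an increasing sequence of full recurrent $H$-algebras, and for which every one-point extension has an extension rule.
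\end{prop}

The idea is to enlarge a given algebra so that an ultrafilter also specifies many external points, together with their patterns. We describe one such enlargement. Let $\bA$ be full and recurrent, and identify it with the algebra of clopen subsets of its Stone space $Y$.

Let $D$ be an orbit of $\St B$ on $M\setminus B$. For $C\supseteq B$, consider the one-point extensions $(a,r)$ over $C$ in which $a\in D$ is wide over $C$. They form a compact space, namely a finite disjoint union of Stone spaces of algebras $\bA_{Ca}$. Let $Y_{B,D}$ be the inverse limit of these spaces over all $C$. Forgetting the new point gives a continuous map $\pi\colon Y_{B,D}\to Y$. For $a$ wide over $C$ and $U\in\bA_{Ca}$, let $[C,a,U]$ be the set of points of $Y_{B,D}$ whose $C$-component has the form $(a,r)$ with $U\in r$. This set is clopen and $\St C$-invariant, and such sets form a basis.

\begin{lem}\label{lem:open}
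We have $\pi[C,a,U]=\sat_CU$. In particular, $\pi$ is open and surjective.
\end{lem}

\begin{proof}
The inclusion from left to right is clear. For the converse, by compactness it suffices to show the following: if $C'\supseteq C$ and $V\in\bA_{C'}$ meets $\sat_CU$, then there is $g\in\St C$ such that $ga$ is wide over $C'$ and $gU\wedge V\neq0$.

After replacing $(a,U)$ by a conjugate over $C$, we have $U\wedge V\neq0$. The set
\[
Z:=\{ga: g\in\St C,\ gU\wedge V\neq0\}
\]
is definable over $C'$. Suppose that $Z\in I_{B,D}$. Then finitely many $\St C$-translates of $Z$ never cover $\St Ca$. So we can choose $g_0,g_1,\ldots\in\St C$ with $g_ia\notin g_lZ$ for $l<i$. This means $g_iU\wedge g_lV=0$ for $l<i$. The elements $g_i(U\wedge V)$ are then pairwise disjoint, contrary to recurrence. Hence $Z$ contains an element that is wide over $C'$.
\end{proof}

Let $Y^+$ be the fibre product over $Y$ of one copy of $Y_{B,D}$ for each index $(B,D,i)$ with $i\in\omega$. The group $H$ acts on $Y^+$, sending the index $(B,D,i)$ to $(gB,gD,i)$. Let $\bA^+$ be the algebra of regular open subsets of $Y^+$ with open stabilizer. It is a full $H$-algebra and contains all clopen sets. We regard $\bA$ as a subalgebra via the surjection $Y^+\to Y$.

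\begin{lem}\label{lem:plus}
The algebra $\bA^+$ is recurrent.
\end{lem}

\begin{proof}
We first fix $E$ and consider a fibre product of finitely many spaces $Y_{B,D}$ with $B\subseteq E$. We claim that no non-empty clopen subset has infinitely many pairwise disjoint $\St E$-translates. The proof is by induction on the number of factors. With no factors the space is $Y$, and the claim holds. So consider $Y_{B,D}\times_YZ$, where the claim holds for $Z$. The projection $\rho\colon Z\to Y$ is open by Lemma~\ref{lem:open}.

It suffices to treat a non-empty set $W=[C,a,U]\times_YV$, where $C\supseteq E$ and $V\subseteq Z$ is clopen and $\St C$-invariant. The element $\rho(V)\in\bA_C$ meets $\sat_CU$, and hence meets $U$. So $V^*:=V\cap\rho^{-1}(U)$ is non-empty. By induction and K\"onig's lemma, there is $n$ such that among any $n$ translates of $V^*$ under $\St E$, two intersect.

Let $g_0,g_1,\ldots\in\St E$. By Lemma~\ref{lem:S1}, after renumbering, the sets $g_i\St Ca$ with $i<n$ have a common element $a'$ which is wide over $C':=\bigcup_{i<n}g_iC$. Multiplying $g_i$ on the right by an element of $\St C$ does not change $g_iW$. So we may assume $g_ia=a'$ for $i<n$. Choose $i<j<n$ with $g_iV^*\cap g_jV^*\neq\emptyset$, and put $U':=g_iU\wedge g_jU\in\bA_{C'a'}$. Then $\rho(g_iV\cap g_jV)$ meets $U'$, so it meets $\sat_{C'}U'=\pi[C',a',U']$. Therefore
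\[
\emptyset\neq[C',a',U']\times_Y(g_iV\cap g_jV)\subseteq g_iW\cap g_jW,
\]
which proves the claim.

Every non-zero element of $\bA^+$ contains a non-empty basic clopen set $W$. Let $J$ be the finite set of indices that $W$ restricts. Choose $C$ such that $W$ is $\St C$-invariant and $B\subseteq C$ for all $(B,D,i)\in J$. Let $g_0,g_1,\ldots\in H$. After passing to a subsequence and multiplying on the left by a fixed element, we may assume that there is $E\subseteq C$ with $g_i\in\St E$ and $g_iC\cap g_jC=E$ for all $i\neq j$. Let $J_0$ consist of the indices in $J$ with $B\subseteq E$. The image $W_0$ of $W$ in the fibre product indexed by $J_0$ is clopen. By the claim, $g_iW_0\cap g_jW_0\neq\emptyset$ for some $i<j$. The index sets $J_0$, $g_i(J\setminus J_0)$ and $g_j(J\setminus J_0)$ are pairwise disjoint. Hence any point of $g_iW_0\cap g_jW_0$ lifts to a point of $g_iW\cap g_jW$.
\end{proof}

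\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
Put $\bA^0:=\{0,1\}$ and $\bA^{n+1}:=(\bA^n)^+$, and let $\bA$ be the union. Let $(a,r)$ be a one-point extension over $B$ for $\bA$, and let $D:=\St Ba$.

Fix $n$ and $U\in r\cap\bA^n$, and form $Y_{B,D}$, $Y^+$ and $\sat_BU$ from $\bA^n$. Let $t_i\colon Y^+\to Y_{B,D}$ be the coordinate with index $(B,D,i)$. Let $\Omega_i\subseteq Y^+$ be the clopen set on which $i$ is the least number with $t_i\in[B,a,U]$. A basic open set restricts only finitely many coordinates. So by Lemma~\ref{lem:open} the union of the $\Omega_i$ is dense in $\sat_BU$. For clopen $Q\subseteq Y_{B,D}$ put
\[
e(Q):=\bigvee_{i\in\omega}\big(\Omega_i\cap t_i^{-1}(Q)\big)\in\bA^{n+1}.
\]
Then $e$ is a $\St B$-equivariant Boolean homomorphism into the algebra of elements below $\sat_BU$. It satisfies $e([B,a,U])=\sat_BU$, and $e(\pi^{-1}V)=V\wedge\sat_BU$ for $V\in\bA^n$.

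Let $s$ be a pattern on $C\supseteq B$ which agrees with $r$ on $\bA_B$. Then $\sat_BU\in s$. Among the clopen sets $Q$ that depend only on the $C$-component, those with $e(Q)\in s$ form an ultrafilter. It determines a one-point extension $F_{n,U}(C,s)$ over $C$ for the algebra $\bA^n$. This extension contains $s\cap\bA^n$, and its restriction to $B$ has the form $(a,r')$ with $U\in r'$. The map $F_{n,U}$ commutes with restriction and with $\St B$.

Direct the pairs $(n,U)$ by increasing $n$ and decreasing $U$, and fix an ultrafilter on this directed set containing all final segments. Let $F(C,s)$ be the limit of the $F_{n,U}(C,s)$ along it. That is, choose $a'$ in the $\St C$-orbit which occurs for almost all $(n,U)$, and let $s'$ consist of the elements of $\bA_{Ca'}$ which belong to the corresponding pattern for almost all $(n,U)$. The properties of the $F_{n,U}$ show that $F$ is an extension rule for $(a,r)$.
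\end{proof}

\begin{nota}
From now on $\bA$ is the algebra of Proposition~\ref{prop:algebra}. We fix an extension rule for each one-point extension.
\end{nota}

\subsection{Factoring sequences of automorphisms}\label{sect:factor}

\begin{prop}\label{prop:factor}
Let $g_n\in\So{A_n}$ for $n\geq1$. There are closed subgroups $S,S'\leq H$ with invariant types such that $g_n\in S'_{(A_n)}S_{(A_n)}$ for all $n$.
\end{prop}

\begin{proof}
We construct ultrafilters $y,y'$ on $\bA$, and let $S,S'$ be their stabilizers in $H$. These are closed, since elements of $\bA$ have open stabilizers. At the same time we construct $s_n\in S_{(A_n)}$ with $s_ng_n^{-1}\in S'$.

At each stage we have a set $C$ and strong patterns $y,y'$ on $C$. For finitely many $n$ we also have a set $E_n\supseteq A_n$ and an element $t_n\in\St{A_n}$, such that $E_n\cup t_nE_n\cup g_nE_n\subseteq C$ and
\begin{equation}\label{eq:inv}
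U\in y\iff t_nU\in y,\qquad g_nU\in y'\iff t_nU\in y'\qquad\text{for all }U\in\bA^\circ_{E_n}.
\end{equation}
Later stages extend $y$, $y'$ and $t_n|_{E_n}$. We may always enlarge $C$ and extend $y,y'$ arbitrarily, and we do so tacitly. A new index $n$ is introduced with $E_n=A_n$ and $t_n=1$. Then \eqref{eq:inv} holds because $g_n$ acts trivially on $\bA^\circ_{A_n}$. In the next two steps we drop the index $n$, and write $y|A$ for $y\cap\bA_A^\circ$.

\emph{Adding a point $a$ to $E$.} Put $A:=Ea$ and assume $A\cup gA\subseteq C$. The strong patterns $r_1:=t(y|A)$ and $r_2:=tg^{-1}(y'|gA)$ on $tA$ agree on $\bA^\circ_{tE}$ with $y$ and $y'$, respectively. By Lemma~\ref{lem:amalg}(1) there is $k\in\So{tE}$ such that we can extend $y$ by $kr_1$ and $y'$ by $kr_2$. We do so, and replace $(E,t)$ by $(A,kt)$.

\emph{Adding a point $b$ to $tE$.} Assume $b\in C$, and put $A:=E\cup\{t^{-1}b\}$ and $C':=C\cup g^{-1}C$. Extend $y$ to a strong pattern on $C'$, and $y'$ to one on $gC'$. The strong patterns $r_1:=t^{-1}(y|tA)$ and $r_2:=t^{-1}(y'|tA)$ on $A$ agree on $\bA^\circ_E$ with the strong patterns $y$ and $g^{-1}y'$ on $C'$, respectively. By Lemma~\ref{lem:amalg}(1) there is $k\in\So E$ such that we can extend $y$ by $kr_1$ and $y'$ by $gkr_2$. We do so, and replace $(E,t)$ by $(kA,tk^{-1})$.

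Both steps preserve \eqref{eq:inv} and the old values of $t$ on $E$.

\emph{Applying an extension rule.} For $h\in H$, say that $h|_B$ \emph{respects} $y$ if $h(y\cap\bA_B)=y\cap\bA_{hB}$. Suppose that $a\notin B$, that $Ba\cup hB\subseteq C$, and that $h|_B$ respects $y$. Let $F$ be the rule for $(a,y\cap\bA_{Ba})$. Its translate $hF$ depends only on $h|_B$. Let $(a',s')$ represent $(hF)(C,y\cap\bA_C)$, and extend $s'$ to a strong pattern on $Ca'$. By Lemma~\ref{lem:amalg}(2), after applying an element of $\St C$ this strong pattern extends $y$. We take it as the new $y$. There is an analogous step for $y'$.

Only countably many tasks arise, and we perform each of them infinitely often. In the limit, $y$ and $y'$ are ultrafilters on $\bA$, and the maps $t_n|_{E_n}$ unite to some $s_n\in\St{A_n}$. By \eqref{eq:inv}, $s_n\in S$ and $s_ng_n^{-1}\in S'$. This gives the factorization $g_n=(g_ns_n^{-1})s_n$.

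By the third step, a finite map $h|_B$ respecting $y$ extends to one that is defined at any given point. Back and forth, it extends to an element of $S$. Now let $a\notin B$, let $F$ be the rule for $(a,y\cap\bA_{Ba})$, and for $C\supseteq B$ put
\[
q(C):=\{a'\in M\setminus C:(a',y\cap\bA_{Ca'})\text{ represents }F(C,y\cap\bA_C)\}.
\]
This set is non-empty by the third step, and it is an $S_{(C)}$-orbit by what we just showed. Since $F$ is an extension rule, $q$ is an invariant type with $a\in q(B)$. So $S$ has invariant types, and likewise $S'$.
\end{proof}

\subsection{Detecting fixed points with random shifts}\label{sect:test}

\begin{nota}
In this and the next subsection, $S\leq H$ is a closed subgroup with invariant types. A finite partial map is \emph{admissible} if it extends to an element of $S$. We fix a countable $S$-invariant family $\cQ$ of invariant types, such that for all $B$ and $a\notin B$ some $q\in\cQ$ has base $B$ and $a\in q(B)$. We also fix a set $A$.
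\end{nota}

If $q$ has base $B$ and $p\colon E\to M$ is admissible with $B\subseteq E$, then the translate $pq$ is a well-defined invariant type with base $pB$. We will often use the following:
\begin{equation}\label{eq:ext}
\text{if }z\in q(E)\text{ and }z'\in(pq)(pE),\text{ then }p\cup\{z\mapsto z'\}\text{ is admissible.}
\end{equation}

The next lemma builds $M$ by realizing invariant types along a linear order. It combines the Ehrenfeucht--Mostowski construction with that of Kat\v etov (for the latter, see~\cite{KM}).

\begin{lem}\label{lem:action}
There are a homomorphism $\Lambda\to S_{(A)}$, a $\Lambda$-invariant linear order $\prec$ on $M\setminus A$, and a $\Lambda$-invariant function $\rk\colon M\setminus A\to\omega$. Each $x\in M\setminus A$ is assigned, equivariantly, a \emph{time} $\tau(x)\in\Q$, a non-empty finite set $\supp(x)\subseteq\Q$, and a type $q_x\in\cQ$ with base $\beta(x)\supseteq A$. These data satisfy:
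\begin{enumerate}
\item[(1)] All points of $\beta(x)\setminus A$ precede $x$ and have smaller rank. If $\beta(x)\subseteq C$ and all points of $C\setminus A$ precede $x$, then $x\in q_x(C)$.
\item[(2)] If $\tau(x)<\tau(x')$, then $x\prec x'$.
\item[(3)] The point $\lambda x$ depends only on the restriction of $\lambda\in\Lambda$ to $\supp(x)$. A set of size $n$ is the support of at most $n$ points.
\item[(4)] Let $w\in M\setminus A$, and let $q\in\cQ$ have base $B\supseteq A$, where $b\preceq w$ for all $b\in B\setminus A$. Let $P$ be a finite set of points following $w$. Then some $x\succ w$ with $q_x=q$ and $\tau(x)=\tau(w)$ precedes all points of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
View $M$ as a homogeneous structure with a relation for each $S$-orbit of tuples. Its automorphism group is $S$. We build an isomorphic structure $X\supseteq A$, rank by rank. All its finite substructures will embed into $M$, so the types in $\cQ$ can be transported to $X$.

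Fix a type in $\cQ$ with base $A$. For each $r\in\Q$ we take one point of rank $0$ with this type, with time $r$ and support $\{r\}$. These points are ordered by time.

At stage $n\geq1$ we treat a pair $(q,w)$ as in (4), taken from the part already built. Choose a finite set $F\subseteq\Q$ with $|F|>n$ that contains the supports of $w$ and of the base of $q$. Add a point $x_{F'}$ of rank $n$ and support $F'$ for each $F'\subseteq\Q$ of size $|F|$. For $\lambda\in\Lambda$, give $x_{\lambda F}$ the type $\lambda q$ and the time $\tau(\lambda w)$. Place it after $\lambda w$ and before all points of smaller rank that follow $\lambda w$. New points placed after the same old point are ordered lexicographically by their supports. These data depend only on $\lambda F$, and are equivariant.

It remains to define the relations. Let $W\supseteq A$ be a finite set closed under taking bases. Map it into $M$ by the identity on $A$, and then in $\prec$-increasing order, sending each $x$ to a realization of its type over the images of its predecessors. By \eqref{eq:ext}, the resulting map is unique up to $S_{(A)}$. Its restriction to a subset closed under bases is a map of the same kind. In particular, the base of each point is mapped by an embedding, so the procedure makes sense. The structures pulled back to the sets $W$ are therefore compatible with each other and with the earlier stages, and $\Lambda$ preserves them.

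We arrange that every pair $(q,w)$ is treated infinitely often. Then (1)--(3) hold by construction. For (4), use a stage beyond the ranks of the points of $P$. By (1) and (4), $X$ realizes every one-point extension of its finite substructures that occurs in $M$. Hence $X$ is isomorphic to $M$ over $A$.
\end{proof}

We let $\Lambda$ act on $M$ as in the lemma, and denote elements of $\Lambda$ and their images in $G$ by the same letters.

\begin{lem}\label{lem:random}
There are a compact set $\cD\subseteq\Lambda$ and a Borel probability measure $\mu$ on $\cD$ such that:
\begin{enumerate}
\item[(1)] $d(r)>r+1$ for all $d\in\cD$ and $r\in\Q$;
\item[(2)] for every $p\in G$, the set of $d\in\cD$ for which $dp$ fixes a point of $M\setminus A$ has measure at most $1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Enumerate $\Q$, and put $N_m:=(m+1)2^{m+1}$. At most $N_m$ points of $M\setminus A$ have their support inside a given set of size $m+1$. We build $d$ by a random back and forth. At step $m\geq0$ we add the first missing rational to the domain if $m$ is even, and to the range if $m$ is odd. The values which keep the partial map increasing and compatible with (1) form a non-empty open interval. Fix $2^{m+2}N_m$ of them, and choose one of these uniformly. Let $\cD$ be the set of outcomes and $\mu$ their distribution. The set $\cD$ is a continuous image of a product of finite sets, so it is compact.

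Suppose that $dp$ fixes $x'\notin A$, and put $x:=px'=d^{-1}x'$. Consider the first step $m$ after which $\supp(x)$ lies in the domain. If $m$ is even, then before the random choice there are at most $N_m$ candidates for $x$, each having the new rational in its support. For each of them, the equation $dx=p^{-1}x$ allows at most one of the values. If $m$ is odd, the same holds for $x'$ and the equation $d^{-1}x'=px'$. So the probability in (2) is at most $\sum_m2^{-m-2}=1/2$.
\end{proof}

\begin{nota}
Let $T$ be the set of all $p\in G$ such that $dp$ is conjugate to $d$ in $G$ for $\mu$-almost all $d\in\cD$.
\end{nota}

\begin{lem}\label{lem:T}\
\begin{enumerate}
\item[(1)] $T$ is analytic for $\sigma$, and $T\subseteq\St A$.
\item[(2)] Let $p\in G$. Suppose that for all $d\in\cD$ and $x\in M$, both $d^nx$ and $(dp)^nx$ are fixed by $p$ for all sufficiently large $n$. Then $p\in T$.
\end{enumerate}
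\end{lem}

\begin{proof}
(1) By (F2), the map $\cD\to(G,\sigma)$ is continuous. So the pairs $(p,d)$ with $dp$ conjugate to $d$ form an analytic subset of $(G,\sigma)\times\cD$. By (F4), $T$ is analytic.

Let $p\in T$. By Lemma~\ref{lem:random}(2) there is $d\in\cD$ such that $dp$ is conjugate to $d$ and has no fixed point outside $A$. The fixed point set of $d$ is exactly $A$, since $d$ increases all times. So $dp$ has $|A|$ fixed points, and these must be the points of $A$. Hence $p\in\St A$.

(2) We use a limit familiar from the theory of contraction groups (compare~\cite{CRW}). Put $v_n:=d^{-n}(dp)^n$. Then
\[
v_{n+1}=d^{-n}\,p\,(dp)^n\qquad\text{and}\qquad v_{n+1}^{-1}=(dp)^{-n}\,p^{-1}d^n .
\]
By hypothesis, $v_nx$ and $v_n^{-1}x$ are eventually constant for each $x$. So $v_n$ converges to some $v\in G$. From $v_n\,dp=d\,v_{n+1}$ we get $dp=v^{-1}dv$.
\end{proof}

\subsection{Covering compact sets by analytic sets}\label{sect:cover}

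The set $T$ is useful only if it is large enough. The next lemma shows that it is. Its proof constructs automorphisms that satisfy the hypothesis of Lemma~\ref{lem:T}(2). Far along every orbit, they will fix a point whenever they fix its base.

\begin{lem}\label{lem:cover}
For every compact $K\subseteq S_{(A)}$ there are $u_1,u_2\in S_{(A)}$ such that
\[
K\subseteq(u_2Tu_2^{-1})(u_1Tu_1^{-1})^{-1}.
\]
\end{lem}

\begin{proof}
We construct $u_1,u_2$ together with elements $p^1_k,p^2_k\in S_{(A)}$ for $k\in K$, such that $p^2_k=kp^1_k$ and $u_j^{-1}p^j_ku_j\in T$.

At each stage we have admissible maps $u_j\colon C_j\to M$ for $j=1,2$, and admissible maps $p^j_k\colon E\to M$ with a common domain. All of them extend the identity on $A$. We use the following terms for side $j$. Let $\theta_j$ be the largest time of a point of $C_j\setminus A$. A point is \emph{past} if it lies in $A$ or has time at most $\theta_j$. It is \emph{covered} if it lies in $C_j$ and $u_j$ sends it into $E$. It is \emph{waiting} if it lies in $\cD C_j\setminus C_j$. There are finitely many waiting points, because $\cD$ is compact. We maintain three conditions.
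\begin{itemize}
\item[(a)] $p^2_k=kp^1_k$ for all $k$, and there are only finitely many distinct maps $p^j_k$.
\item[(b)] $C_j$ is closed under taking bases, and $u_jC_j$ contains $E$ and all the sets $p^j_kE$.
\item[(c)] Every past point of $\cD C_j$ is covered.
\end{itemize}
By (c), all waiting points follow all points of $C_j\setminus A$. Since $K$ is compact, the finiteness in (a) for one side implies it for the other. Initially $E=A$, the set $C_j$ consists of $A$ and one point of rank $0$, and all maps are identities. There are four operations.

\emph{Inserting.} Let $q\in\cQ$ have base $B$ with $A\subseteq B\subseteq C_j$, and let $z\in(u_jq)(u_jC_j)$. By Lemma~\ref{lem:action}(4) there is $x$ with $q_x=q$ and $\tau(x)=\theta_j$ which follows $C_j\setminus A$ and precedes all waiting points. Add $x$ to $C_j$ and put $u_jx:=z$. This is admissible by \eqref{eq:ext}. The points of $\cD x$ have time greater than $\theta_j+1$, so they become waiting. Taking $B=C_j$ and a suitable $q$, we can in this way add any point to the range of $u_j$. We call this a \emph{free} insertion.

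\emph{Extending.} To add a point to $E$, extend the maps $p^1_k$ admissibly, treating equal maps equally. Define the $p^2_k$ by (a), and restore (b) by free insertions on both sides. By choosing the new point and its image suitably, we can also add a given point to the range of a given $p^1_k$. Finitely many such steps add it to the range of every $p^1_k$.

\emph{Advancing side $j$.} Let $\theta$ be the least time of a waiting point. We treat the waiting points of time $\theta$ in $\prec$-increasing order. Let $f$ be the next one. It follows $C_j\setminus A$ and is the first waiting point. Its base is contained in $\cD C_j$ and contains no waiting point, so all points of $\beta(f)$ are covered. Thus $q:=u_jq_f$ has its base $B$ inside $E$. Choose $z\in q(u_jC_j)$, add $f$ to $C_j$, and put $u_jf:=z$. We add $z$ to $E$, and extend each of the finitely many maps $p=p^j_k$ in turn:
\begin{itemize}
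\item if $p$ fixes $B$ pointwise, put $pz:=z$;
\item otherwise choose $z'\in(pq)(u_jC_j)$, insert it on side $j$ with the type $u_j^{-1}pq$, and put $pz:=z'$.
\end{itemize}
Both extensions are admissible by \eqref{eq:ext} and (b). On the other side, define the maps by (a), and restore (b) by free insertions. The insertions on side $j$ precede the remaining waiting points, and all new waiting points on side $j$ have time greater than $\theta+1$. So the operation ends, and then (c) holds again. For the same reason, repeated advancing makes $\theta_j$ arbitrarily large.

\emph{Catching up.} To add a given point $x$ to $C_j$, first advance side $j$ until $x$ is past. Let $W$ be the least set containing $x$ which contains, with each point $w$, the set $\beta(w)\setminus A$ and all past points of $\cD w$. This set is finite: bases lower the rank, $\beta$ is equivariant, and elements of $\cD$ raise times by more than $1$. List $W$ by increasing rank, and within each rank by decreasing time. Treat each $w\in W$ in this order. If $w\notin C_j$, add it to $C_j$ with any admissible value of $u_j$. Then make $w$ covered by the extending operation. When $w$ is added, its base and all past points of $\cD w$ are already covered. So (b) and (c) are preserved.

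Using these operations we make $u_1$, $u_2$ and all $p^1_k$ total and surjective. The limits lie in $S_{(A)}$, since $S$ is closed.

Fix $j$, $k\in K$ and $d\in\cD$, and put $p:=u_j^{-1}p^j_ku_j$. Call a point \emph{regular} if it entered $C_j$ as one of the points $f$ in an advance of side $j$. A waiting point can enter $C_j$ in no other way, so every point that is ever waiting is regular. By construction, a regular point $f$ has the following properties:
\begin{itemize}
\item[(i)] $\beta(pf)=p\beta(f)$;
\item[(ii)] if $p$ fixes $\beta(f)$ pointwise, then $pf=f$;
\item[(iii)] $df$ and $dpf$ are regular.
\end{itemize}

We first show, by induction on the rank of $x\notin A$, that $p$ fixes $d^nx$ for all large $n$. Consider a stage at which $x\in C_j$. By (c), the first of the points $d^nx$ that is not past is waiting. So it is regular, and by (iii) so are all later ones. By induction, $p$ fixes $\beta(d^nx)=d^n\beta(x)$ pointwise for all large $n$. Now (ii) applies.

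Call $x$ \emph{good} if $p$ fixes $(dp)^nx$ for all large $n$. Points of $A$ are good, and $x$ is good if and only if $dpx$ is. If $f$ is regular, then by (i) and (iii) the point $(dp)^nf$ is regular with base $(dp)^n\beta(f)$. So by (ii), a regular point is good if all points of its base are.

We show that $dx$ is good for every $x\notin A$, by induction on the moment at which $x$ entered $C_j$. The points of $\beta(x)$ entered earlier, so all points of $\beta(dx)=d\beta(x)$ are good. If $dx$ is regular, it is therefore good. Otherwise $x$ was added while catching up, and $dx$ was already covered at that moment. By (b), the point $pdx$ then entered $C_j$ before $x$. So $d(pdx)$ is good, and hence $dx$ is good.

As $d$ is surjective, every point is good. By Lemma~\ref{lem:T}(2), $p\in T$.
\end{proof}

\begin{prop}\label{prop:cont}
If $S\leq H$ is closed and has invariant types, then the inclusion $S\to(G,\sigma)$ is continuous.
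\end{prop}

\begin{proof}
Let $K\subseteq S$ be compact. For each $A$, cover $K$ by finitely many cosets $tS_{(A)}$. By Lemmas~\ref{lem:T}(1) and~\ref{lem:cover}, there are $\sigma$-analytic sets $T_{A,t}$ with
\[
t^{-1}K\cap S_{(A)}\subseteq T_{A,t}\subseteq\St A .
\]
The set
\[
\bigcap_A\ \bigcup_t\ (K\cap tS_{(A)})\times tT_{A,t}
\]
is analytic in $K\times(G,\sigma)$. It contains $(k,k)$ for every $k\in K$. If it contains $(k,g)$, then $g$ and $k$ agree on every $A$, so $g=k$. Thus it is the graph of the inclusion of $K$, which is therefore Borel by (F4).

Every Borel probability measure on $S$ is concentrated on a countable union of compact sets. So the inclusion $S\to(G,\sigma)$ is universally measurable, and by (F3) it is continuous.
\end{proof}

\begin{cor}\label{cor:strong}
Every $\sigma$-neighbourhood of $1$ contains $\So A$ for some $A$.
\end{cor}

\begin{proof}
Let $A_1\subseteq A_2\subseteq\cdots$ exhaust $M$, and let $g_n\in\So{A_n}$. By Proposition~\ref{prop:factor} we have $g_n=s_n's_n$, where $s_n\to1$ in $S$ and $s_n'\to1$ in $S'$. By Proposition~\ref{prop:cont}, both sequences tend to $1$ for $\sigma$. Hence so does $g_n$. Since the $g_n$ were arbitrary, the statement follows.
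\end{proof}

\subsection{Removing the Galois groups}\label{sect:galois}

If all Galois groups are finite, then Corollary~\ref{cor:strong} already says that the identity $G\to(G,\sigma)$ is continuous. In general one more argument is needed. This is the step that fails for the counterexample of~\cite{BEKP}.

Let $\Sigma$ be the set of pointwise limits in $G$ of sequences that tend to $1$ for $\sigma$. Equivalently, $s\in\Sigma$ if $(s,1)$ lies in the closure of the diagonal in $G\times(G,\sigma)$. So $\Sigma$ is a closed normal subgroup of $G$.

\begin{lem}\label{lem:sep}
All orbits of $\Sigma$ on $M$ are finite.
\end{lem}

\begin{proof}
Let $L_A$ be the $\sigma$-closure of $\So A$. By Corollary~\ref{cor:strong}, every $\sigma$-neighbourhood of $1$ contains some $L_A$. Each $s\in\Sigma$ is the $\sigma$-limit of a sequence tending pointwise to $1$. Almost all terms of that sequence lie in $\St A$, and so normalize $\So A$. Hence $\Sigma$ normalizes $L_A$.

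Suppose that $\Sigma a$ is infinite, and put $D:=Ga$. By normality, all $\Sigma$-orbits in $D$ are infinite. Consider the two-sorted structure consisting of $\cM$, the group $\Sigma$, and its action, and Skolemize it in a countable language. By Neumann's lemma, $\Sigma$ can move any finite subset of $D$ off any finite set. So we can choose $h_0,h_1,\ldots\in\Sigma$ such that $h_ib\neq h_lb$ whenever $l<i$ and $b\in D$ is a value of one of the first $i$ terms at arguments among $h_0,\ldots,h_{i-1}$.

Take an indiscernible sequence $(s_r)_{r\in\Q}$ based on the tails of $(h_i)$, and form its Skolem hull. By $\omega$-categoricity we may identify the first sort of the hull with $\cM$. The orbit relations of $\Sigma$ on tuples are $\emptyset$-definable in $\cM$. So each $s_r$ acts as an automorphism that preserves every $\Sigma$-orbit of tuples. As $\Sigma$ is closed, we may regard $s_r$ as an element of $\Sigma$. We obtain a new action of $\Lambda$ on $\cM$, with $\lambda s_r\lambda^{-1}=s_{\lambda(r)}$. Let $M_{<r}$ be the set of points of $M$ in the hull of $\{s_{r'}:r'<r\}$. Then
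\begin{equation}\label{eq:differ}
s_rb\neq s_{r'}b\qquad\text{for all }r<r'\text{ and }b\in D\cap M_{<r}.
\end{equation}

For $n\in\omega$, let $\Lambda_n$ be the group of elements of $\Lambda$ supported in the interval $(n,n+1)$. It fixes $M_{<n}$ pointwise. It is isomorphic to $\Lambda$, which is divisible, so it has no proper subgroup of finite index. Thus for each $A$ the group $\Lambda_n$ acts by elements of $\So A$ for all large $n$. Choose rationals $n<q_n<r_n<n+1$ and $\lambda_n\in\Lambda_n$ with $\lambda_n(q_n)=r_n$, and put
\[
t_n:=s_{r_n}^{-1}s_{q_n}=\lambda_n\cdot s_{q_n}^{-1}\lambda_n^{-1}s_{q_n}.
\]
For each $A$ we have $t_n\in L_A$ for all large $n$. So $t_n\to1$ for $\sigma$. Since $\sigma$ is completely metrizable, there are $n_1<n_2<\cdots$ such that the products $v_i:=t_{n_i}t_{n_{i+1}}\cdots$ converge for $\sigma$. Put $a_i:=v_ia\in D$.

Choose $i$ such that $a,a_1\in M_{<n}$, where $n:=n_i$. Then
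\[
a_i=t_{n_{i-1}}^{-1}\cdots t_{n_1}^{-1}a_1\in M_{<n}.
\]
The group $\Lambda_n$ commutes with $t_m$ for $m>n$. Centralizers are $\sigma$-closed, so it commutes with $v_{i+1}$. Therefore $\Lambda_n$ fixes $a_{i+1}$ as well as $a_i$. From $a_i=t_na_{i+1}$ we get $s_{r_n}a_i=s_{q_n}a_{i+1}$. Apply an element of $\Lambda_n$ that fixes $q_n$ and sends $r_n$ to some $r'>r_n$. This gives $s_{r'}a_i=s_{q_n}a_{i+1}=s_{r_n}a_i$, contradicting \eqref{eq:differ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $a\in M$, the orbit $\Sigma a$ is finite by Lemma~\ref{lem:sep}. It is invariant under the stabilizer of $a$ in $G$, because $\Sigma$ is normal. Since $\cM$ has no algebraicity, $\Sigma a=\{a\}$. So $\Sigma$ is trivial, which means that the diagonal is closed in $G\times(G,\sigma)$. By the closed graph theorem for Polish groups, $\sigma$ is the topology of pointwise convergence.
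\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $A_0$ be the set of named elements. In case~(a), the open subgroup $\St B$ is amenable. So it preserves a probability measure on the compact space of types over $M$ extending a given type over $B$, and (b) holds. In case~(b), the definable sets of measure $0$ form an S1 ideal. In case~(c), the definable sets that fork over $B$ form an S1 ideal, by the theorem of Ben Yaacov and Chernikov that forking in an $\mathrm{NTP}_2$ theory satisfies the chain condition over extension bases~\cite[Section~2]{BC}. They state this for indiscernible sequences of parameters. Our formulation follows by Ramsey's theorem, since there are only finitely many types of each length over $B$.

Thus Theorem~\ref{thm:main} applies, and every isomorphism onto a Polish group is a homeomorphism. Countable $\omega$-categorical structures with topologically isomorphic automorphism groups are bi-interpretable~\cite{AZ}. If neither has algebraicity, they are bi-definable (\cite{Rubin}; see also~\cite{MP}).
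\end{proof}

\section{Open Problems}\label{sect:open}

The chain condition implies that all finite sets containing $A_0$ are extension bases for $1$-types. There are $\omega$-categorical structures without finite extension bases, even monadically NIP ones~\cite{Chernikov}. In our proof the condition is used only to obtain Proposition~\ref{prop:factor}.

\begin{quest}
Does the automorphism group of every countable $\omega$-categorical structure without algebraicity have a unique Polish group topology?
\end{quest}

With algebraicity, the example of~\cite{BEKP} shows that one has to factor out a compact normal subgroup. Lemma~\ref{lem:sep} suggests that this might suffice. The main obstacle in our argument is Lemma~\ref{lem:action}(3), since infinitely many algebraic elements could share a support.

\begin{quest}
Let $\cM$ be $\omega$-categorical and satisfy the chain condition. Do all Polish group topologies on $\Aut(\cM)$ agree modulo its largest compact normal subgroup?
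\end{quest}

Finally, our argument needs $\sigma$ to be Polish, and so it says nothing about arbitrary subgroups of countable index. The following question is in the spirit of Lascar's work~\cite{Lascar91} on the small index property.

\begin{quest}
Let $\cM$ be $\omega$-categorical and satisfy the chain condition. Does every subgroup of countable index in $\Aut(\cM)$ contain $\So A$ for some finite set $A$?
\end{quest}

\end{document}
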